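\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Id}{{\bf 1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bp}{{\bf p}}
\newcommand{\bh}{{\bf h}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{{\rm op}}
\newcommand{\ti}{\tilde}

\begin{document}

\title[Bilinear Hilbert transforms along polynomial curves]
{The bilinear Hilbert transform along arbitrary polynomial curves in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $L^p\times L^q\to L^r$ estimates, in the local $L^2$ range, for the bilinear Hilbert transform along any two polynomial curves in $\R^n$. The bound depends only on the exponents and the degree. No curvature, independence or non-resonance condition is imposed.
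\end{abstract}

\maketitle

\section{Introduction}

For a polynomial curve $P:\R\to\R^n$, the operator
$$f\mapsto p.v.\int f(x-P(t))\frac{dt}{t}$$
is bounded on $L^p(\R^n)$ for $1<p<\infty$, uniformly in the coefficients of $P$. This belongs to the theory surveyed by Stein and Wainger \cite{SW} and extended to variable submanifolds in \cite{CNSW}. The subject of this article is the bilinear counterpart
\begin{equation}\label{defT}
T(f,g)(x)=\int_{a<|t|<b} f(x-P_1(t))\,g(x-P_2(t))\,\frac{dt}{t}.
\end{equation}

For linear $P_1,P_2$ on the line, the estimates are due to Lacey and Thiele \cite{LT}, and they were made uniform in \cite{GL}. Fan and Li \cite{FL} studied the pair $(t,t^2)$ with a kernel containing the factor $e^{i|t|^{-\beta}}$, and pointed to the Hilbert kernel and to general polynomials as the problems ahead. The pair $(t,t^2)$ was settled by Li \cite{Li}. Other curves on the line were treated in \cite{Lie1,LX,GaL}, and the resonant pair $(t,c_1t+c_2t^2)$ very recently in \cite{Lie3}. For moment curves with more functions see \cite{GLZ}. In the plane, Christ, Durcik and Roos \cite{CDR} handled $P_1=(t,0)$, $P_2=(0,t^2)$. The triangular Hilbert transform, $P_1=(t,0)$, $P_2=(0,t)$, was bounded in \cite{OAI}; see \cite{THT} for the full H\"older range.

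In these results, either curvature gives decay at high frequencies, or the curves are lines, or the operator is a one-dimensional combination of the two. A general pair is of none of these kinds. For $P_1=(t,t^2,0,0)$ and $P_2=(0,0,t,t^2)$, the kernel is singular along a curve, there is no smoothing, and the symmetries include multiplication both by arbitrary bounded functions and by nonlinear polynomial phases. Our main result covers every pair.

\begin{theorem}\label{thm1}
Let $2<p,q<\infty$, $1<r<2$ and $1/r=1/p+1/q$. If $P_1,P_2:\R\to\R^n$ are polynomials of degree at most $d$, then
$$\|T(f,g)\|_r\le C_{d,p,q}\|f\|_p\|g\|_q .$$
The constant does not depend on $n$, on $a,b$, or on the coefficients.
\end{theorem}

By the method of rotations, the same bound holds for polynomial maps on $\R^k$ and odd homogeneous kernels that are integrable on the sphere. Taking the curves $(P,0)$ and $(0,t,\dots,t^d)$, with $g(x,v)$ a localized function $\psi(x)e^{iN(x)\cdot v}$, one sees that Theorem \ref{thm1} also contains, for $p>2$, the polynomial Carleson theorem \cite{Lie2} and its analogue along curves. The latter was proposed by Pierce and Yung \cite{PY}; see \cite{HL} for a resonant case.

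The proof has two parts. The first (Sections \ref{secInv} and \ref{secOsc}) is an inverse theorem at one scale: the only obstructions to decay are polynomial identities, multiplied by functions of single variables. We use the degree lowering of Peluse and Prendiville \cite{PP}, an exchange of directions in the manner of Frantzikinakis and Kuca \cite{FK}, and the symmetry argument of Green and Tao \cite{GT}. The passage from oscillation to sublevel sets follows Christ \cite{Ch}, and our extremal choice of sets resembles the spread sets of \cite{KM}. Two nonstandard results are quoted, from \cite{KKL} and \cite{COS}; they are stated where they are used.

The second part (Sections \ref{secDec} to \ref{secSum}) sums the scales by least squares approximation. Frequencies are ranked by counting their neighbours, a device going back to Fefferman \cite{Fe}. The idea of attaching a monotone matrix energy to each variable of a triangular form is, to our knowledge, due to \cite{OAI}. No result of that paper is used.

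We obtain only the local $L^2$ range, and the following remains open.

\medskip
\noindent{\bf Question 1.} Does Theorem \ref{thm1} hold for all $1<p,q,r<\infty$? Does it hold for variable curves, in the spirit of \cite{CNSW}?

\section{A Reduction}\label{secRe}

Let $\gamma(t)=(t,\dots,t^d)$ and
$$\Omega=\{(x,y,z)\in\R^{3d}:x+y+z=\gamma(t)\text{ for some }t\},\qquad d\sigma=dx\,dy\,dt .$$
This measure is symmetric in $x,y,z$. We always write $F=F(x,y)$, $G=G(y,z)$, $H=H(z,x)$.

\begin{theorem}\label{thm2}
If $2<p_i<\infty$ and $\sum_{i=0}^2 1/p_i=1$, then
$$\Big|\int_{\Omega\cap\{a<|t|<b\}}FGH\,\frac{d\sigma}{t}\Big|\le C\|F\|_{p_0}\|G\|_{p_1}\|H\|_{p_2}.$$
\end{theorem}

This implies Theorem \ref{thm1}. After translating $f$ and $g$, we have $P_1=A\gamma$ and $P_2=B\gamma$ with linear maps $A,B$. For $u\in\R^n$ apply Theorem \ref{thm2} to
$$h(u+Ax+By),\qquad f(u-A(y+z)+By),\qquad g(u+Ax-B(x+z)),$$
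each cut off to a large ball. Integrate in $u$, use H\"older's inequality, divide by the volume of the ball, and let its radius tend to infinity.

Two standard facts are used throughout.

\smallskip
{\bf (P)} Let $\phi$ be a real polynomial of bounded degree on a fixed box. If it has a nonconstant coefficient of size $\lambda$, then $\int e^{i\phi}=O(\lambda^{-c})$. If $|\phi|\le R$ on a set of measure $\delta$, then its coefficients are $O(R\delta^{-C})$.

{\bf (S)} A smooth compactly supported measure on $\gamma$, or a product of two such measures, has Fourier transform $O(|\xi|^{-c})$. Hence convolution with it maps $L^p$ to $L^2$ for some $p<2$ and is locally compact on $L^2$, and a high convolution power is a bounded function. The associated bilinear form on $L^2$ changes by $O(\rho^c)$ if an argument is translated by $\rho$, or is replaced by its averages over a grid of mesh $\rho$. Smooth amplitudes may be inserted, by Fourier expansion.

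\begin{lemma}\label{lemker}
There is $\kappa\in C_c^\infty(\Omega)$, with support as close to $0$ as we like, such that $\int\kappa\,\Phi\,d\sigma=0$ whenever $\Phi$ depends on only two of $x,y,z$, and such that $\psi(t)=\iint\kappa\,dx\,dy$ is odd, vanishes near $0$, and satisfies $\sum_j2^j\psi(2^jt)=1/t$.
\end{lemma}

\begin{proof}
Differentiating $(1,e^{-\xi\cdot\gamma(t)},e^{-\zeta\cdot\gamma(t)})$ $k$ times in $t$ multiplies it, entry by entry, by a vector $v_k\in\R[\xi,\zeta,t]^3$. Since this module is Noetherian, $v_m=\sum_{k<m}c_kv_k$ for some $m$ and some polynomials $c_k$. Give $t$ degree $-1$, and give $\xi_i,\zeta_i$ degree $i$. Then $v_k$ is homogeneous of degree $k$, so $c_k$ may be taken homogeneous of degree $m-k>0$. In particular $c_k(0,0,t)=0$.

In the coordinates $(x,y,t)$, the operator $\mathcal L=\partial_t^m-\sum c_k(\partial_x,\partial_y,t)\partial_t^k$ therefore annihilates every function of two of $x,y,z$. Choose $\psi$ as in the statement with $m$ vanishing moments; a finite combination of dyadic dilates of the usual choice will do. Write $\psi=(-1)^m\rho^{(m)}$ with $\rho\in C_c^\infty$, and put $\kappa=\mathcal L^*(\chi(x,y)\rho(t))$ with $\int\chi=1$.
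\end{proof}

Let $\Pi=\{x+y+z=0\}$, identified with each of the planes of $(x,y)$, $(y,z)$, $(z,x)$. For $\bp\in\Pi$, let $\La_{j,\bp}$ be the form $\int\kappa FGH\,d\sigma$, evaluated after the functions are translated by $\bp$ and rescaled by the dilation $x_i\mapsto2^{-ij}x_i$. Up to two kernels of bounded $L^1$ norm, the form in Theorem \ref{thm2} is a finite sum $\sum_j\int_\Pi\La_{j,\bp}\,d\bp$.

A {\it box} of scale $j$ is a product of dyadic intervals of lengths $2^{-j},\dots,2^{-dj}$. A {\it triple} $I=(I_x,I_y,I_z)$ consists of three boxes of one scale. Its {\it squares} are $I_x\times I_y$, $I_y\times I_z$, $I_z\times I_x$, viewed as subsets of $\Pi$. Their intersection, when it has positive measure, is a {\it cell}; it is a product of $d$ triangles. The cells form nested partitions of $\Pi$, and each square is a union of $2^d$ cells.

Call $\bp$ good at scale $j$ if the support of $\La_{j,\bp}$ lies in a triple of scale $j$ whose three squares lie in a single cell of scale $j-1$. The good points form a periodic set with a positive density independent of $j$. To see this, take in each coordinate a triangle whose three neighbours have the same parent. After averaging over translates of the functions, it is enough to integrate $|\La_{j,\bp}|$ over good points. Thus we may attach to each cell $Q$ one form $\La_Q=\La_{j,\bp}$, supported in a triple $I=I(Q)$ one generation below $Q$ whose squares lie in $Q$. We must then bound $\sum|Q||\La_Q|$.

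\begin{theorem}\label{thm3}
Let $\cT$ be a finite family of cells, all contained in $Q_0\in\cT$, and let $|F|,|G|,|H|\le1$. Suppose that for every $Q\in\cT$ the means of $|F|^2,|G|^2,|H|^2$ over the corresponding squares of $Q$ are at most $\alpha_0,\alpha_1,\alpha_2\le1$. Then
$$\sum_{Q\in\cT}|Q||\La_Q(F,G,H)|\le C(\min\alpha_i)^c\prod_i\alpha_i^{1/p_i}\,|Q_0| .$$
\end{theorem}

To deduce Theorem \ref{thm2}, let the functions be bounded by the indicators of sets $E_i$. Sort the cells by the dyadic sizes $\alpha_i$ of the densities of $E_i$ in their squares. The maximal cells of one class have total measure $\lesssim\min_i|E_i|/\alpha_i\le\prod(|E_i|/\alpha_i)^{1/p_i}$. Summing over the classes gives the restricted type estimate, and multilinear interpolation gives Theorem \ref{thm2}.

In proving Theorem \ref{thm3} we may assume $\alpha_0\le\alpha_1\le\alpha_2$ and $|\La_Q|\le1/2$. Norms on boxes and squares refer to normalized measure. When a single cell is under discussion, it is rescaled to unit size.

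\section{A Decomposition}\label{secDec}

\subsection{Frequencies}
A {\it relation} is a triple $q=(q_0(x,y),q_1(y,z),q_2(z,x))$ of real polynomials whose sum vanishes on $\Omega$. An {\it atom} for $F$ is a function $e^{iq_0(x,y)}a(x)b(y)$, where $q$ is a relation and $|a|,|b|\le1$. Atoms for $G$ and $H$ are defined in the same way. The following lemma is proved in Sections \ref{secInv} and \ref{secOsc}.

\begin{lemma}\label{leminv}
There is $D=D(d)$ with the following property. Let $\|F\|_2\le1$ on $I_x\times I_y$ and $|G|,|H|\le1$. If $|\langle F,\phi\rangle|\le\delta$ for all atoms $\phi$ whose relation has degree at most $D$, then
$$|\La_Q(F,G,H)|\le C\exp(-c\log^c(1/\delta)).$$
The same holds with the roles of the functions permuted.
\end{lemma}

Until Section \ref{secInv}, all relations have degree at most $D$. They form a finite-dimensional space, invariant under the dilations and under translations by $\Pi$. Let $\|q\|_Q$ be the supremum of
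$$|q_0(x,y)-q_0(x',y)-q_0(x,y')+q_0(x',y')|$$
over the triple of $Q$. This seminorm decreases with $Q$, and it contracts by a factor $O(2^{-l})$ in $l$ generations.

Suppose $\|q\|_Q=0$, so that $q_0=A(x)-B(y)$. Differentiating the relation in $t$, with $x$ and $z$ fixed, shows that $q_1-B(y)$ does not depend on $y$. Hence $q$ is {\it trivial}, that is, of the form $(A(x)-B(y),B(y)-\Gamma(z),\Gamma(z)-A(x))$. Equivalence of norms, and (P) applied after a $TT^*$ argument, give two facts.

\smallskip
{\bf (N)} On the triple of $Q$, $q$ differs uniformly by $O(\|q\|_Q)$ from a trivial relation.

{\bf (F)} On squares $l$ generations below, the operators with kernels $e^{iq_0},e^{iq_1},e^{iq_2}$ have norm $O((2^{-Cl}\|q\|_Q)^{-c})$.

\subsection{Least squares}
An {\it end} is one of the three functions together with one of its variables. We describe the end $(F,y)$. A {\it list} $\cA$ is a finite family of bounded functions $\phi_i(x,y)$, with repetitions allowed. Its {\it weight} is $w=\sum\|\phi_i\|_\infty^2$. For $U\subset\Pi$ and $\mu>0$ put
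$$L_\mu(U,\cA)=\min_u\int_U\Big(\big|F-\sum u_i(x)\phi_i\big|^2+\mu\sum|u_i(x)|^2\Big).$$
This loss decreases when the list grows, and also when $U$ is partitioned and the pieces are treated separately.

On a square, fix $x$ and let $Bu=\sum u_i\phi_i(x,\cdot)$. The minimizer is $u=(B^*B+\mu)^{-1}B^*F$, and it satisfies $\mu|u|^2\le1$. Put $\Theta^\mu=B(B^*B+\mu)^{-1}B^*$. The normalized loss is $\|F\|_2^2-\cE$, where $\cE=\langle\Theta^\mu F,F\rangle$ is the {\it energy}. On any set, the loss is at least $(1-w/\mu)\int|F|^2$. The loss of a competitor $u'$ exceeds the minimum by exactly
\begin{equation}\label{pyth}
\|B(u-u')\|_2^2+\mu\|u-u'\|_2^2 .
\end{equation}

A {\it system} assigns to each cell $Q\subset Q_0$ a list $\cA(Q)$, which grows as $Q$ shrinks. Let $S$ be the square of $I(Q)$ belonging to the end, and let $Q^{-l}\subset Q_0$ be the $l$-th ancestor of $Q$. Put
$$\Delta_l(Q)=\frac1{|S|}\Big(L_\mu(S,\cA(Q^{-l}))-\sum_{Q'}L_\mu(Q',\cA(Q'))\Big),$$
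where $Q'\subset S$ runs over the cells $l$ generations below $S$. This quantity dominates the gain of energy between any two intermediate partitions of $S$ with intermediate lists.

The total loss over all cells of scale $j$ decreases in $j$. For $Q$ of scale $j$, the sum of the $|S|\Delta_l(Q)$ is at most the decrease of this total from scale $j-l$ to scale $j+l+1$. So, if all weights are at most $w\le\infty$, telescoping gives
\begin{equation}\label{bessel}
\sum_Q|Q|\Delta_l(Q)\lesssim l\,\min(1,w/\mu)\,\alpha_0|Q_0| .
\end{equation}

Lists will be produced by the following {\it selection}. Fix $\delta>0$ and a family of functions bounded by $1$, and take $\mu=1$. Go through the squares from large to small, each inheriting the list of its parent. On each square, add members $\phi$ of the family to the list until
\begin{equation}\label{sel}
\E_x\big|\E_y(F-\Theta^1F)\bar\phi\big|^2\le\delta^2\quad\text{for all $\phi$ in the family.}
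\end{equation}
Each addition lowers the normalized loss by at least $\delta^2/2$. Hence the squares at which additions occur have total measure, counted with multiplicity, at most $2\delta^{-2}$ times that of the initial squares.

\subsection{Tops}
Let $\delta_s=2^{-2^s}$ for $s\ge0$, and $\delta_{-1}=1$. Only finitely many scales and values of $s$ will be needed, so all lists are finite.

For each $s\ge0$, run the selection with $\delta=\delta_s$ for the end $(F,y)$. Use the family of all $e^{iq_0}b(y)$, where $q$ is a relation and $|b|\le1$, and start from the square of $Q_0$. Do the same for $(G,z)$ and $(H,x)$. Each selected function is a {\it top} $\tau$. It has a level $s$, a square $S_\tau$ and a relation $q^\tau$.

Next, for each top $\tau$, each of the six ends and each $r\ge0$, run the selection with $\delta=\delta_r$ and with the relation fixed to be $q^\tau$. Start from the squares of the scale of $S_\tau$ that meet $S_\tau$. This produces functions of one variable. Multiplied by $\delta_r^{3/2}$, they are the {\it flat functions} of $\tau$. They are shared between the two ends that use the same variable. Whichever end produced it, a flat function $\beta(y)$ is used as $e^{iq_1^\tau}\beta$ for $(G,y)$ and as $e^{iq_0^\tau}\bar\beta$ for $(F,y)$. The other variables are treated likewise.

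For $\bp\in\Pi$, let $N_s(\bp)$ be the number of tops of level $s$ whose squares contain $\bp$, plus the total weight of those flat functions of tops of level $s$ whose squares contain $\bp$. Then $\int N_s\lesssim\delta_s^{-2}|Q_0|$. A cell is {\it exceptional} if it lies in a cell on which, for some $s$, the mean of $N_s$ exceeds $C\delta_s^{-3}$. For large $C$ the exceptional cells cover at most half of $Q_0$. By iterating in the maximal exceptional members of $\cT$, we need only sum over non-exceptional cells.

The tops and flat functions {\it present} in a non-exceptional cell are those whose squares contain it. In an exceptional cell, we declare present those of its last non-exceptional ancestor.

\subsection{Clusters}
Fix a dyadic $\eta$, and consider the non-exceptional $Q\in\cT$ with $\eta/2<|\La_Q|\le\eta$. We choose levels $s_1<s_2<s_3$ and then numbers $N,L_0,L,\mu_*^{-1},W$, in this order, each large in terms of its predecessors. Here $N\ge C\eta^{-1}\delta_{s_3}^{-9}$. Write $\ell$ for any quantity at most $C\log^C(1/\eta)$. All our requirements can be met with
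$$\log N,\ L_0,\ L,\ \log\mu_*^{-1},\ W\le\ell .$$
An error is {\it negligible} if these choices make it an arbitrarily small multiple of $\eta^{10}$. Finally, let $s_0$ be the largest $s\ge-1$ with $\delta_s\ge\eta^\e$, where $\e>0$ is a small constant fixed in Section \ref{secSum}.

For $k\ge0$, let $S^k(Q)$ be the set of tops $\tau$ of level at most $s_3$, present in $Q$, for which at least $2^k$ such tops $\tau'$ satisfy $\|q^\tau-q^{\tau'}\|_Q\le1$. These sets grow as $Q$ shrinks, and they are empty for $2^k>N$. Write $Q^-=Q^{-W}$, and let $Q^+$ denote any cell $W$ generations below $I(Q)$. Two relations are {\it far} if their distance in $\|\cdot\|_Q$ is $\gtrsim2^{W/2}$.

\begin{lemma}\label{lemclu}
There is a family of disjoint sets $\cC$ of tops, called clusters, each with a rank $k$ and a relation $q^{\cC}$, with these properties.

(a) $\cC\subset S^k(Q^-)$, and its members are within $O(2^{-W})$ of $q^\cC$ in $\|\cdot\|_Q$. All other members of $S^k(Q^-)$ are at distance at least $2^{W/2}$ from $q^\cC$. Different clusters are far from each other.

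(b) The set $R^k$ of members of $S^k(Q^-)$ lying in no cluster of rank $k$ is contained in $S^{k+1}(Q^+)$ for every $Q^+$.
\end{lemma}

\begin{proof}
Call $\tau\in S^k(Q^-)$ isolated if every $\tau'\in S^k(Q^-)$ satisfies
$$\|q^\tau-q^{\tau'}\|_{Q^-}\le2\quad\text{or}\quad\|q^\tau-q^{\tau'}\|_Q\ge2^{W/2}.$$
In that case let $\cC(\tau)$ consist of the $\tau'$ of the first kind. Two such sets are equal or far. The clusters of rank $k$ are the sets $\cC(\tau)$ that do not meet $S^{k+1}(Q^-)$, with $q^\cC=q^\tau$. A cluster of higher rank lies in $S^k(Q^-)\setminus\cC$, so (a) follows.

If $\tau$ is not isolated, there is $\tau'\in S^k(Q^-)$ such that the unit balls about $\tau$ and $\tau'$ are disjoint at $Q^-$, while both are within distance $1$ of $\tau$ at $Q^+$. So $\tau\in S^{k+1}(Q^+)$. If $\tau$ is isolated and $\cC(\tau)$ meets $S^{k+1}(Q^-)$, then the unit ball about that member at $Q^-$ is within distance $1$ of $\tau$ at $Q^+$. The same conclusion follows.
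\end{proof}

We {\it discard} $Q$ in three cases:
\begin{itemize}
\item $Q$ is within $W$ generations of $Q_0$;
\item a top of level at most $s_0$ is present in $Q$ but not in $Q^-$;
\item a top $\tau$ of level at most $s_0$, present in $Q^-$, is at distance less than $2^{W/2}$ from some $q^\cC$ without belonging to $\cC$.
\end{itemize}
In the last case, with $k$ the rank of $\cC$, we have $\tau\notin S^k(Q^-)$ and $\tau\in S^k(Q^+)$ for all $Q^+$. For given $\tau$ and $k$, this happens for $O(W)$ cells of any chain. Hence
\begin{equation}\label{disc}
\sum_{Q\text{ discarded}}|Q|\le\ell\,\eta^{-2\e}|Q_0| .
\end{equation}

We use the following systems.
\begin{itemize}
\item The tops of level $s_1$ selected for $F$ whose squares contain the cell; and, for each $k$, those of them that lie in $S^k$. Here $\mu=1$. For $G$ and $H$ use the levels $s_2$ and $s_3$.
\item For each end, the flat functions present that belong to the tops of one level $s\le s_0$. This {\it system of level $s$} does not depend on $\eta$.
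\item For each end, the flat functions present that belong to the tops in $S^k$. This is the {\it system of rank $k$}.
\end{itemize}
Let $a_0(Q)^2$ be the sum of $\Delta_W(Q)$ over the systems of the first kind for $F$, plus the sum of $\int_{\mu_*}^\infty\Delta_W(Q)\,d\mu/\mu$ over the other systems for both ends of $F$. Define $a_1,a_2$ in the same way from $G,H$. By (\ref{bessel}),
\begin{equation}\label{light}
\sum_Q|Q|a_i(Q)^2\le\ell\,\alpha_i|Q_0| .
\end{equation}
For $b=(b_0,b_1,b_2)$ put
$$\mathcal B(b)=b_0\min\big(b_1,(b_0+b_1+b_2)^{1+c}\big),$$
where $c$ comes from Lemma \ref{lemcub} below.

For a triple $J\subset I$ let $\kappa(J)=\int_J\kappa\,d\sigma$. Write $F_\cC=Fe^{-iq^\cC_0}$, and define $G_\cC,H_\cC$ likewise. We regard these as kernels of operators between the spaces $L^2(J_x),L^2(J_y),L^2(J_z)$, so that the mean of their product over $J$ is a trace. Define
$$\La^\cC(F,G,H)=\sum_J\kappa(J)\tr_J(F_\cC G_\cC H_\cC),$$
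where $J$ runs over the triples $L$ generations below $I$. Our decomposition is
$$\La_Q=\La^{\rm err}+\sum_\cC\La^\cC .$$
In the next two sections $Q$ is fixed and is not discarded.

\section{The Error Term}\label{secErr}

\subsection{Some lemmata}
Let $T_z$ be the bilinear form in $x,y$ obtained from $\kappa\,d\sigma$ by fixing $z$. Let $T^l_z$ be the same form after $\kappa\,d\sigma$ is averaged over the triples $l$ generations below $I$. By (S),
\begin{equation}\label{smooth}
\|T_z-T^l_z\|_\op\lesssim2^{-cl},
\end{equation}
and likewise when $x$ or $y$ is fixed.

\begin{lemma}\label{lemorth}
Consider a square at most $L$ generations below $I$.

(a) Take lists of total weight at most $N$, such that relations from different lists are far. For $\mu\ge\mu_*$, the energy of their union is the sum of their energies, up to $\min(1,1/\mu)$ times a negligible error.

(b) If $|F|\le2N$, then $\sum_\cC\|F_\cC\|_{S^{5/2}}^{5/2}\lesssim\|F\|_2^{5/2}+N^{-100}$, where $S^p$ is the Schatten class.
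\end{lemma}

\begin{proof}
For (a), the energy is $\E_x\langle(B^*B+\mu)^{-1}B^*F,B^*F\rangle$. By (F), the off-diagonal blocks of $B^*B$ have mean norm $O(N2^{-cW})$. Apply the resolvent identity.

For (b), the singular values below $N^{-C}$ contribute at most $N^{-100}$ if $C$ is large. The others number at most $N^{C'}$, and their singular vectors $u,v$ are bounded by $N^{C'}$. By (F), the functions $e^{iq_0^\cC}u\otimes\bar v$ are orthonormal up to $N^{C''}2^{-cW}$. Bessel's inequality then bounds the sum of the squares of these singular values by $2\|F\|_2^2$.
\end{proof}

\begin{lemma}\label{lemcub}
Let $\phi_0(x,y),\phi_1(y,z),\phi_2(z,x)\ge0$ be supported in the squares of $I$, with $\|\phi_i\|_2\le b_i$. If $\phi_i\lesssim1$, then
$$\int\phi_0\phi_1\phi_2\,d\sigma\lesssim\mathcal B(b).$$
The same holds, up to a negligible error, if $\phi_i\le2N$ and the $L^2$ norms of $\phi_i$ on the squares $L_0$ generations below $I$ are $O(1)$.
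\end{lemma}

\begin{proof}
By two applications of the Cauchy--Schwarz inequality, the integral is at most $b_0$ times the square root of
$$\int\phi_1^2(y,z)\,\phi_2^2\big(z+\gamma(t')-\gamma(t),\gamma(t)-y-z\big)\,dy\,dz\,dt\,dt' .$$
After a linear change of variables, this is a convolution form of the kind in (S). In the second case we replace $\phi_i^2$ by its averages $L_0$ generations below, at a cost $O(N^42^{-cL_0})$. We then have bounded functions $g_i$ with $\|g_i\|_1\le b_i^2$. The form is $O(b_1^2)$. It is also $O(\|g_1\|_p\|g_2\|_p)=O((b_1b_2)^{2/p})$ for some $p<2$.
\end{proof}

\subsection{The estimate}

\begin{lemma}\label{lemerr}
Up to a negligible error, $|\La^{\rm err}(F,G,H)|\lesssim\mathcal B(a+\eta^5)$, where $\eta^5$ is added to each $a_i$.
\end{lemma}

\begin{proof}
Let $s=s_1$. On each square $L$ generations below $I$, put $F'=\Theta^1F$, using the tops of level $s$ selected for $F$ at that square or above it. If there are more than $\delta_s^{-9}$ of them, put $F'=0$ instead. As $Q$ is not exceptional, these overflowing squares have relative measure $O(\delta_s^6)$. We have $|F'|\le\delta_s^{-5}$.

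On each square $L_0$ generations below $I$, put $F''=\Theta^1F$, using only those tops of level $s$ selected for $F$ that belong to clusters. Then $|F''|\lesssim\delta_s^{-3/2}$. Define $G',G''$ and $H',H''$ in the same way, with $s_2$ and $s_3$.

\smallskip
{\it Step 1: $F-F'$ may be dropped.} We claim that for $|g|,|h|\le1$,
\begin{equation}\label{unif}
|\La^{\rm err}(F-F',g,h)|\lesssim\exp(-c\log^c(1/\delta_s)).
\end{equation}
For $\La_Q$ this follows from (\ref{sel}) and Lemma \ref{leminv}. For the traces, fix $J$ whose square does not overflow. Each $|\tr_J((F-F')_\cC g_\cC h_\cC)|$ is at most $\delta_s$ by (\ref{sel}), since $g_\cC h_\cC$ is an average of bounded kernels of rank one.

By Lemma \ref{lemorth}(b), only $O(\theta^{-5/2})$ clusters have $\|g_\cC\|_{S^{5/2}}\ge\theta$. By the same lemma and H\"older's inequality, the other clusters contribute $O(\theta^{1/2})$. So the sum over $\cC$ is $O(\delta_s^c)$. On overflowing squares it is $O(1)$. This proves (\ref{unif}).

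Apply (\ref{unif}) to $F$, then to $G$, then to $H$. If $s_1,s_2,s_3$ are chosen large in this order, we may replace $(F,G,H)$ by $(F',G',H')$ with a negligible error.

\smallskip
{\it Step 2: $\La^{\rm err}$ annihilates $F''$.} Let $|g|,|h|\le2N$. By (N), $F''$ is, up to $O(N2^{-W})$, a sum of at most $N2^{CL_0}$ atoms $\phi=e^{iq_0^\cC}a(x)b(y)$. Since $q^\cC$ is a relation,
$$(\La_Q-\La^\cC)(\phi,g,h)=\int(T_z-T^L_z)\big(a\,h_\cC(z,\cdot),b\,g_\cC(\cdot,z)\big)\,dz=O(N^22^{-cL}).$$
For $\cC'\ne\cC$, (F) gives $\La^{\cC'}(\phi,g,h)=O(N^22^{-cW})$. So $\La^{\rm err}(F'',g,h)$ is negligible, and the same is true for $G''$ and $H''$. It remains to estimate
\begin{equation}\label{lll}
\La^{\rm err}(F'-F'',G'-G'',H'-H'').
\end{equation}

{\it Step 3: $\|F'-F''\|_2\lesssim a_0+\eta^5$.} For a set $A$ of tops, let $\cE(A)$ be the mean energy, $L_0$ generations below $I$, of the members of $A$ selected for $F$ at level $s$. Write $S^k=S^k(Q^-)$. By Lemmas \ref{lemclu}(a) and \ref{lemorth}(a), up to negligible errors,
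$$\cE(S^k)=\cE(\text{clusters of rank }k)+\cE(R^k),$$
and therefore
$$\cE(S^0)-\cE(\text{all clusters})=\sum_k\big(\cE(R^k)-\cE(S^{k+1})\big).$$
By Lemma \ref{lemclu}(b), each summand is at most $\Delta_W(Q)$ for the system $S^{k+1}$. The energy of the lists defining $F'$ exceeds $\cE(S^0)$ by at most $\Delta_W(Q)$ for the full system. Now use (\ref{pyth}). The overflowing squares add $O(\delta_s^{3/2})$ to the norm.

\smallskip
{\it Step 4.} The three differences in (\ref{lll}) have $L^2$ norm at most $2$ on each square $L_0$ generations below $I$. So Lemma \ref{lemcub} bounds the part of (\ref{lll}) coming from $\La_Q$.

Let $\phi_i$ be the $L^2$ norms of these differences on the squares $L$ generations below $I$. By Lemma \ref{lemorth}(b) and H\"older's inequality, the sum over $\cC$ of the traces on $J$ is $O(\phi_0\phi_1\phi_2)$, up to a negligible error. Lemma \ref{lemcub} applies to the $\phi_i$ as well.
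\end{proof}

\section{The Main Term}\label{secMain}

\subsection{A change of basis}
Suppose $\cC$ contains a top of level at most $s_0$. Let $s$ be the least level in $\cC$, let $\cC^*$ be the set of its tops of level $s$, and assign $\cC$ to the system of level $s$. Put $\delta(\cC)=\delta_{s-1}$. For any other cluster put $\cC^*=\cC$ and $\delta(\cC)=\delta_{s_0}$, and assign $\cC$ to the system of its rank. We claim that
\begin{equation}\label{size}
\|F_\cC\|_\op\lesssim\min(\alpha_0,\delta(\cC))^{1/2}\quad\text{on }I_x\times I_y,
\end{equation}
and similarly for $G$ and $H$.

The bound by $\alpha_0^{1/2}$ is clear. Suppose $\delta(\cC)=\delta_{s'}$ with $s'\ge0$. Since $Q$ is not discarded, all tops of level $s'$ present in $Q$ are far from $q^\cC$. By (\ref{sel}) and (F), $|\langle F_\cC,u\otimes b\rangle|\le2\delta_{s'}$ on the square of $Q$, whenever $\|u\|_2\le1$ and $|b|\le1$. The function $F_\cC^*u$ is bounded by $1$, so we may take $b$ to be its conjugate. This gives (\ref{size}).

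Take the flat functions of the tops $\tau\in\cC^*$ that are present in $Q$. By (N), $q^\tau-q^\cC$ is trivial up to $O(2^{-W})$. Absorb the corresponding unimodular factors into the flat functions. We obtain for each of the variables $x,y,z$ one list of functions of that variable, common to both of its ends. It is equivalent to the original lists, up to negligible errors.

For a box $J_y$ let $B:\ell^2\to L^2(J_y)$ be the map defined by the list for $y$, and put
$$U^\mu_{J_y}=\sqrt\mu\,(B^*B+\mu)^{-1}B^*,\qquad U_{J_y}=(U^\mu_{J_y})_{\mu\ge\mu_*}.$$
The operator $U_{J_y}$ takes values in $L^2([\mu_*,\infty),d\mu/\mu;\ell^2)$, a space that does not depend on $J_y$. The spectral theorem gives
\begin{equation}\label{UU}
U^*U=\Theta^{\mu_*}\le1,\qquad (U^\mu)^*U^\mu\le1-\Theta^\mu .
\end{equation}

Let $\mu_*\le\mu\le1$. Apply (\ref{sel}) for one $\tau\in\cC^*$, with the largest $r$ such that $\delta_r^3\ge\mu$, and choose the test function as in the proof of (\ref{size}). The loss only decreases when the list grows, and it increases by at most a factor $2^{Cl}$ on a smaller box. So on squares $l\le L$ generations below $I$,
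\begin{equation}\label{capt}
\|(1-\Theta^\mu)^{1/2}G_\cC\|_\op\lesssim2^{Cl}\mu^c .
\end{equation}
The same holds at each of the six ends.

For $1\le l\le L$ define the increments
$$Y^\mu_{\cC,l}(y,z)=(U^\mu_{J_y}-U^\mu_{I_y})\,G_\cC(\cdot,z),$$
where $J_y\ni y$ is $l$ generations below $I_y$. Let $X^\mu_{\cC,l}(x,z)$ be defined in the same way from the end $(H,x)$. By (\ref{pyth}), $\|Y^\mu_{\cC,l}\|_2^2$ is at most the gain of energy of the list of $\cC^*$ in $l$ generations.

Within one system, the sets $\cC^*$ are far from each other and from the remaining tops. For a system of rank $k$ we use here the tops of $S^k(Q^-)$. For a system of level $s$ we use the fact that $Q$ is not discarded. The remaining tops have a nonnegative gain of energy. So Lemma \ref{lemorth}(a) gives
\begin{equation}\label{incr}
\sum_{\cC\text{ in the system}}\|Y^\mu_{\cC,l}\|_2^2\le
\begin{cases}\Delta_l(Q)&\text{for a system of level }s,\\ \Delta_W(Q)&\text{for a system of rank }k,\end{cases}
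\end{equation}
up to $\min(1,1/\mu)$ times a negligible error. The other ends satisfy the same estimate.

\subsection{The tri-linear form}
For a triple $J\subset I$ put $\ti F(J)=U_{J_x}F_\cC U_{J_y}^*$, and define $\ti G(J),\ti H(J)$ cyclically. Let $F^{\mu\nu}_\cC=U^\mu_{I_x}F_\cC(U^\nu_{I_y})^*$ be the blocks of $\ti F(I)$. By (\ref{size}), (\ref{UU}) and (\ref{capt}),
\begin{equation}\label{block}
\|F_\cC^{\mu\nu}\|_\op\lesssim\min\big(\alpha_0^{1/2},\delta(\cC)^{1/2},\mu^c,\nu^c\big).
\end{equation}
Define
$$\mathcal P_F(Q)=\sum_{l=1}^L2^{-cl}\sum_\cC\int_{\mu_*}^\infty\!\!\int_{\mu_*}^\infty\|F_\cC^{\mu\nu}\|_\op\|X^\mu_{\cC,l}\|_2\|Y^\nu_{\cC,l}\|_2\frac{d\mu}{\mu}\frac{d\nu}{\nu},$$
and define $\mathcal P_G,\mathcal P_H$ cyclically.

\begin{lemma}\label{lemmain}
Up to a negligible error,
$$\sum_\cC|\La^\cC(F,G,H)|\lesssim L\,\mathcal B(a+\eta^5)+\mathcal P_F+\mathcal P_G+\mathcal P_H .$$
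\end{lemma}

\begin{proof}
For $J$ lying $l$ generations below $I$, with parent $\hat J$, put
$$\kappa_l(J)=\kappa(J)-\kappa(\hat J)|J|/|\hat J| .$$
Since $\kappa(I)=0$, we have $\La^\cC=\sum_{l=1}^L\sum_J\kappa_l(J)\tr_J(F_\cC G_\cC H_\cC)$. By Lemma \ref{lemker}, summation against $\kappa_l$ annihilates every quantity that depends on only two of $J_x,J_y,J_z$. We write $\equiv$ for equality modulo such quantities and negligible errors.

By (\ref{UU}) and (\ref{capt}) with $\mu=\mu_*$, the trace is $\equiv\tr(\ti F(J)\ti G(J)\ti H(J))$. Write $\ti F(J)=\ti F(I)+\dot F$, do the same for $G$ and $H$, and expand. A term with at most one dotted factor depends on at most two boxes, so it drops out.

For a term with two dotted factors we have
\begin{align*}
\tr(\ti F(I)\dot G\dot H)&\equiv\tr\big(\ti F(I)\ti G(J)\ti H(J)\big)\equiv\tr\big(\ti F(I)\,U_{J_y}G_\cC\,H_\cC U_{J_x}^*\big)\\
&\equiv\E_{z\in J_z}\big\langle\ti F(I)\,Y_{\cC,l}(y,z),X_{\cC,l}(x,z)\big\rangle .
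\end{align*}
The second step removes $\Theta^{\mu_*}$ in the variable $z$, by (\ref{capt}). The third step subtracts terms that are independent of $J_x$ or of $J_y$. For fixed $z$, the kernel $\kappa_l$ defines the form $T^l_z-T^{l-1}_z$. So (\ref{smooth}), which extends to functions with values in a Hilbert space, bounds the sum of these terms by $C\mathcal P_F$.

It remains to treat $\tr(\dot F\dot G\dot H)$. Let $\phi_0^2=\sum_\cC\|\dot F\|_{S^2}^2$, a function of $(J_x,J_y)$, and define $\phi_1,\phi_2$ likewise. The sum $\sum_\cC\|\ti F(J)\|^2_{S^2}$ is at most a sum of energies of far lists. Hence $\phi_0\lesssim1$ by Lemma \ref{lemorth}(a). Also
$$\dot F=\big[(U_{J_x}-U_{I_x})F_\cC\big]U_{J_y}^*+U_{I_x}\big[F_\cC(U_{J_y}-U_{I_y})^*\big],$$
and the operators $U$ are contractions. So (\ref{incr}) gives $\|\phi_0\|_2\lesssim a_0+\eta^5$.

Finally $|\kappa_l(J)|\lesssim\sigma(\hat J)$. Replace each $\phi_i$ by its maximum over squares with the same parent. Lemma \ref{lemcub} then bounds the contribution of each $l$ by $C\mathcal B(a+\eta^5)$.
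\end{proof}

\section{Sum of the $\La_Q$'s}\label{secSum}

We now prove Theorem \ref{thm3}. Fix $\theta>0$ so small that $(1-\theta)/2>1/p_i$ for all $i$ and $1-\theta>1/p_0+1/p_1$. Since $\alpha_0\le\alpha_1\le\alpha_2$,
\begin{equation}\label{alph}
\bar\alpha:=(\alpha_0\alpha_1)^{\frac{1-\theta}2}\alpha_2^\theta\le\prod\alpha_i^{1/p_i},\qquad(\alpha_0\alpha_1\alpha_2)^{\frac{1-\theta}2}\le\alpha_0^c\prod\alpha_i^{1/p_i}.
\end{equation}
If $\eta\le\ell\,\mathcal B(b)$, then a geometric mean of the two bounds in $\mathcal B$ gives
\begin{equation}\label{gain}
\eta\le\ell\,\eta^{c_1}(b_0b_1)^{1-\theta}(b_0+b_1+b_2)^{2\theta},\qquad c_1=\frac{c\theta}{2+c}.
\end{equation}
Take $\e=c_1/4$. Lemma \ref{lemcub}, applied to $|F|,|G|,|H|$, shows that only values $\eta\lesssim\alpha_0^{1/2}$ occur. It also shows that (\ref{gain}) holds with $b_i=\alpha_i^{1/2}$. By (\ref{disc}), the discarded cells therefore contribute at most $\ell\eta^{c_1/2}\bar\alpha|Q_0|$ for each $\eta$.

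For any other cell, the negligible errors in Lemmas \ref{lemerr} and \ref{lemmain} can be absorbed, because $|\La_Q|>\eta/2$. Hence either $\eta\le\ell\,\mathcal B(a)$ or $\eta\lesssim\mathcal P_F+\mathcal P_G+\mathcal P_H$. By (\ref{gain}), (\ref{light}) and H\"older's inequality, the cells of the first kind contribute at most $\ell\eta^{c_1}\bar\alpha|Q_0|$. Summing these two contributions over dyadic $\eta\lesssim\alpha_0^{1/2}$ gives $O(\alpha_0^c\bar\alpha|Q_0|)$.

For the second kind we sum $|Q|\mathcal P_F(Q)$. We use the geometric mean
$$\|F^{\mu\nu}_\cC\|_\op\lesssim\alpha_0^{(1-\theta)/2}\big(\delta(\cC)\min(1,\mu)\min(1,\nu)\big)^{c}$$
of the bounds in (\ref{block}). The errors in (\ref{incr}) are absorbed as before.

The system of level $s$ does not depend on $\eta$, and its weight is $O(\delta_s^{-3})$. So (\ref{incr}), (\ref{bessel}) and the Cauchy--Schwarz inequality bound its contribution, {\it for all $\eta$ together}, by a constant times
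$$\alpha_0^{\frac{1-\theta}2}(\alpha_1\alpha_2)^{\frac12}|Q_0|\,\delta_{s-1}^c\sum_ll2^{-cl}\Big(\int_0^\infty\min(1,\mu)^c\min\big(1,\delta_s^{-3}/\mu\big)^{\frac12}\frac{d\mu}\mu\Big)^2 .$$
The integral is $O(2^s)$, so this is summable in $s$.

For the systems of rank $k$ we have $\delta(\cC)=\delta_{s_0}\lesssim\eta^{\e/2}$. In the same way, they contribute at most $\ell\eta^c\alpha_0^{(1-\theta)/2}(\alpha_1\alpha_2)^{1/2}|Q_0|$ for each $\eta$, which is summable. The terms $\mathcal P_G$ and $\mathcal P_H$ are treated identically. In view of (\ref{alph}), Theorem \ref{thm3} follows from Lemma \ref{leminv}.

\section{The Tri-linear Inverse Estimate}\label{secInv}

Fix $0<\eta<1/2$. A positive number is {\it substantial} if it is at least $\exp(-C\log^C(1/\eta))$, and {\it moderate} if its reciprocal is substantial. ``Many'' means a set of substantial measure. Two functions {\it correlate} if their pairing is substantial. The constants change a bounded number of times.

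Unless otherwise stated, functions are bounded by $1$, which we restore by dividing by moderate constants. Variables range over bounded sets, and polynomials have bounded degree. All selections can be made measurably.

Put $\La_0(F,G,H)=\int_\Omega FGH\,d\sigma$, with $G,H$ of bounded support. Let $\cS$ be the class of functions $e^{iq(x,y)}a(x)b(y)$, where $q$ is an {\it arbitrary} real polynomial and $|a|,|b|\le1$. For a polynomial $P(t)$, let $\|P\|$ be the size of its nonconstant coefficients. The next lemma is proved in Section \ref{secOsc}.

\begin{lemma}\label{lemosc}
Let $P_x(t)$ be real polynomials of degree at most $D\ge d$, measurable in $x$. Suppose that $f$ and $g$ have bounded support and that
$$\iint g(x)f(x-\gamma(t))e^{iP_x(t)}\,dx\,dt$$
is substantial. Then there is a polynomial $\varphi$, of degree bounded in terms of $d$ and $D$, such that $\|P_x+\varphi(x-\gamma(\cdot))\|$ is moderate for many $x$ with $g(x)\ne0$.
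\end{lemma}

\subsection{Some lemmata}

\begin{lemma}\label{lematom}
(a) Let $\phi$ be an atom and $\|G\|_2\le1$. If $\La_0(\phi,G,H)$ is substantial, then $G$ correlates with an atom. The same holds with the roles permuted.

(b) If $\La_0(\phi,G,H)$ is substantial for some $\phi\in\cS$, then it is substantial for some atom $\phi$.
\end{lemma}

\begin{proof}
(a) Let $\phi=e^{iq_0}ab$. For fixed $z$, the form is a convolution form in $Ge^{-iq_1}b$ and $He^{-iq_2}a$. By (S) we may average the first function in $y$ over a grid of substantial mesh. For one box $J$ of the grid, $\int|\int_JGe^{-iq_1}b\,dy|\,dz$ is then substantial. This is the claim.

(b) Let $\phi=e^{iq}ab$. Consider polynomials in $(x,t)$, of a suitable bounded degree, modulo those of the form $A(x)+B(\gamma(t)-x)$. For many $z$ we can apply Lemma \ref{lemosc} and then (P) in $x$. They show that the class of $q(x,\gamma(t)-x-z)$ has moderate norm. This class is a polynomial in $z$, and it depends linearly on $q$. By (P), $q$ is at moderate distance from a polynomial $q_0$ whose class vanishes for all $z$. Choosing $A$ and $B$ linearly, we obtain polynomials in $z$ as well, so $q_0$ extends to a relation. Now expand $e^{i(q-q_0)}$ in a Fourier series.
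\end{proof}

Let $\Delta_h\Phi=\Phi(\cdot+h)\bar\Phi$, and let $\Delta_\bh$ be its iterate for $\bh=(h_1,\dots,h_r)$, where $h_i$ lies in a subspace $V_i\subset\R^{2d}$. Let $\Phi$ have bounded support. It is {\it $(V_1,\dots,V_r)$-large} if $\iint\Delta_\bh\Phi$ is substantial. It is {\it $(V_1,\dots,V_r)$-structured} if $\Delta_\bh\Phi$ correlates with a member of $\cS$ for many $\bh$. Write $V_x=\R^d\times0$ and $V_y=0\times\R^d$, and let
$$\cD(x,y)=\int G(y,z)H(z,x)\,dt,\qquad z=\gamma(t)-x-y .$$

Below, $b_i$ is a bounded function independent of $h_i$. For $\omega\in\{0,1\}^r$, the tuple $\bh^\omega$ has $h_i'$ in place of $h_i$ when $\omega_i=1$. Repeated use of the Cauchy--Schwarz inequality gives three rules.

\smallskip
(i) If $\int\Phi(X+\sum h_i)\phi_\bh(X)\prod b_i(X,\bh)\,dX\,d\bh$ is substantial with $\phi_\bh\in\cS$, then $\Phi$ is $(V_1,\dots,V_r)$-structured. If $\phi_\bh=1$, it is $(V_1,\dots,V_r)$-large. The factor $\Phi(X+\sum h_i)$ may be replaced by $\Delta_\bh\Phi(X)$.

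(ii) A $(V_1,\dots,V_r)$-structured function is large for the same subspaces followed by boundedly many copies of $V_x$ and $V_y$. Indeed, these differences annihilate $\cS$.

(iii) Suppose $\iint\Delta_\bh\cD\cdot\phi_\bh$ is substantial, where $|\phi_\bh|\le1$. Then for many $(\bh,\bh')$ the form $\La_0(\psi,G',H')$ is substantial for some $G',H'$. Here $\psi$ is the product of the $\phi_{\bh^\omega}$, conjugated when $|\omega|$ is odd.

\smallskip
For (iii), expand only the factor $\cD(X+\sum h_i)$, and double each $h_i$ with $X$ and $t$ fixed. Then $G',H'$ are products of translates of $G,H$ and their conjugates.

\begin{lemma}\label{lemint}
If $\Phi$ is $(V_x)$-structured, then it correlates with $e^{iN(y)\cdot x}\phi(x,y)$ for some $\phi\in\cS$ and some measurable $N$.
\end{lemma}

\begin{proof}
Let $q_h$ be the polynomial phase associated with $h$. Double $y$ to remove the factor that depends only on $x$, and fix the new variable $y'$. Put $u_y(x)=\Phi(x,y)\bar\Phi(x,y')$ and $p_h(x,y)=q_h(x,y)-q_h(x,y')$. There is a set $\mathcal H$ of substantial measure such that
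\begin{equation}\label{hyp}
\int\Big|\int u_y(x+h)\bar u_y(x)e^{ip_h(x,y)}dx\Big|dy\quad\text{is substantial for each }h\in\mathcal H .
\end{equation}

Insert a phase $b(h,y)$ supported in $\mathcal H$ to remove the absolute value, and double $h$. Substitute $x=s-h-h'$ and fix $s$. The factors $u_y$ then depend on only one of $h,h'$. So, with $A_h(h',y)=p_h(s-h-h',y)$, the function $\exp i(A_h(h',y)-A_{h'}(h,y))$ has a substantial box norm on $\mathcal H\times\mathcal H$, on average over $y$.

The phase in this box norm is a polynomial in $y$ that vanishes at $y'$. By (P), its coefficients are moderate for many quadruples. Fix two of the four variables. For many $(h,h')$ we get
$$A_h(h',\cdot)-\alpha(h,\cdot)=A_{h'}(h,\cdot)+\beta(h',\cdot)+\text{(a moderate polynomial)},$$
where $\alpha$ and $\beta$ are polynomials in $y$. Apart from the error, the left side is polynomial in $h'$ and the right side is polynomial in $h$.

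By H\"older's inequality and (P), we can choose an interpolating set of points $h'$, with substantial determinant, such that this identity holds at all of them for many $h$. For those $h$, interpolation shows that $p_h(x,y)-\alpha(h,y)$ is within a moderate polynomial of one fixed polynomial $P(h,x,y)$. By pigeonholing, and adjusting $P$, we can make this error smaller than any given substantial number. Returning to (\ref{hyp}), we find that for many $y$ and suitable $b$,
$$\iint u_y(x+h)\bar u_y(x)b(h,y)e^{iP(h,x,y)}\,dx\,dh$$
is substantial.

Christ and Oliveira e Silva \cite{COS} proved that such an integral, with three $L^2$ functions of $x+h$, $x$ and $h$, is $O(\lambda^{-c})$. Here $\lambda$ is the distance of the phase from the sums of polynomials in $x+h$, in $x$ and in $h$. By (P) in $y$, it follows that $P=q(x+h,y)+q'(x,y)+q''(h,y)$ up to a moderate polynomial. Expand the exponential of this remainder in a Fourier series. Plancherel's theorem then shows that $u_ye^{iq(\cdot,y)}$ has a substantial Fourier coefficient for many $y$.
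\end{proof}

\begin{lemma}\label{lemlow}
If $\cD$ is $(V_1,\dots,V_r,V_x)$-structured, then it is $(V_1,\dots,V_r)$-structured. The same holds with $V_y$ in place of $V_x$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemint} to $\Delta_\bh\cD$. For many $\bh$ we obtain
$$\phi_\bh=e^{iq(x,y)+iN_\bh(y)\cdot x}a(x)b(y),$$
where $b$ is supported in a set $Y_\bh$ of substantial measure, and $\int\Delta_\bh\cD\cdot\phi_\bh\,dx$ is positive and substantial for {\it each} $y\in Y_\bh$. Put $\phi_\bh=0$ for the other $\bh$.

Use (iii) and fix $z$. Since $x=\gamma(t)-y-z$, Lemma \ref{lemosc} applies with base variable $y$. Its phase is $\ti N(y)\cdot\gamma(t)$ plus a polynomial in $(y,t)$, where $\ti N=\sum_\omega(-1)^{|\omega|}N_{\bh^\omega}$. Reading off the coefficients of $t,\dots,t^d$, we see that $\ti N$ is at moderate distance from a polynomial map for many $y\in Y_\bh$. By pigeonholing, the distance can be made as small as we need.

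Fix $\bh'$. On these $y$, the function $e^{iN_\bh(y)\cdot x}$ is therefore a polynomial phase times factors of the form $b_i$, up to a harmless error. Apply (i).
\end{proof}

For a subspace $V\subset\R^{2d}$ consider the following assertion.

\smallskip
$\mathrm A(V)$: {\it if $\phi$ is invariant under translations by $V$ and $\La_0(\phi,G,H)$ is substantial, then $\phi$ correlates with an atom of bounded support.}

\begin{lemma}\label{lemrem}
Assume $\mathrm A(V)$. If $\cD$ is $(V_1,\dots,V_r,V)$-large, then it is $(V_1,\dots,V_r)$-structured.
\end{lemma}

\begin{proof}
Apply (iii) with $\phi_\bh=\int_V\overline{\Delta_\bh\cD}(\cdot+v)\,dv$. The product $\psi$ is $V$-invariant, so it correlates with an atom $\chi$. Write $\psi=\phi_\bh\psi'$ and expand $\phi_\bh$. As $\psi'$ is $V$-invariant, $\overline{\Delta_\bh\cD}\,\psi'$ correlates with a translate of $\chi$. For fixed $\bh'$, $\psi'$ is a product of factors $b_i$. Apply (i).
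\end{proof}

We next quote the main theorem of Kravitz, Kuca and Leng \cite{KKL}. Fix polynomials ${\bf P}_1,\dots,{\bf P}_m:\mathbb Z\to\mathbb Z^n$ that are nonconstant and have nonconstant differences. Let them have degrees $d_i$ and leading coefficients $v_i$. Suppose $|f_i|\le1$ are supported in $[M]^n$, that $\delta^{-C}\le K\le M^{1/\max d_i}$, and that
$$\Big|\sum_X\E_{k\le K}f_0(X)\prod_if_i(X+{\bf P}_i(k))\Big|\ge\delta M^n .$$
Then the box norm of $f_0$ along the progressions $v_i\cdot[-K^{d_i},K^{d_i}]$, each repeated boundedly many times, is $\gtrsim\delta^C$ when normalized by $M^n$.

The same statement holds on Euclidean space, for polynomials $P_i(\tau)=\sum_{1\le j\le d_i}v_{ij}\tau^j$ with bounded real coefficients, $\tau\in[0,1]$, and segments $[-1,1]v_{id_i}$. To see this, take the $f_i$ continuous and periodize them. Apply the theorem to the functions $(n_{ij})\mapsto f_l(X+\sum n_{ij}v_{ij}K^{-j})$ and the polynomials ${\bf P}_i(k)=\sum_je_{ij}k^j$. Then integrate in $X$ and let $K\to\infty$.

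\begin{lemma}\label{lempet}
Let $V$ contain neither $V_x$ nor $V_y$. There are subspaces $V_1,\dots,V_m\supsetneq V$, depending only on $V$, with the following property. If $\phi$ is $V$-invariant and $\La_0(\phi,G,H)$ is substantial, then $\cD$ is $(V_1,\dots,V_m)$-large.
\end{lemma}

\begin{proof}
We may replace $\phi$ by the conjugate of $\cD_V=\int_V\cD(\cdot+v)\,dv$, times a smooth cutoff. For fixed $z$, the form has the shape
$$\iint\Phi(x,t)\prod_jf_j(x-p_j(t))\,dx\,dt,\qquad p_1=0,\quad p_2=\gamma,$$
where $\Phi$ comes from $\phi$.

A Cauchy--Schwarz step along the flow $(x,t)\mapsto(x+p(t+h)-p(t),t+h)$, with $p$ one of the $p_j$, removes the factors whose polynomials differ from $p$ by a constant. It doubles $\Phi$ and the other factors. By Bergelson's PET induction \cite{Be}, a fixed finite sequence of such steps removes all the $f_j$. Integrating in $z$, we find that
$$\iint\prod_\omega\phi_\omega(X+P_\omega(s))\,dX\,ds$$
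is substantial. Here $s=(t,h_1,\dots,h_r)$, each $\phi_\omega$ is $\phi$ or $\bar\phi$, the $P_\omega$ are fixed polynomial maps, and $P_0=0$.

Suppose $\omega_i=1$, and set all entries of $s$ except $h_i$ equal to zero. The polynomial $p$ of the $i$-th step becomes $0$ or $\gamma$, so $P_\omega$ becomes $(0,\gamma(h_i))$ or $(\gamma(h_i),0)$. Hence every $P_\omega$ with $\omega\ne0$ is nonconstant modulo $V$. Fix a direction $s_1$ at which the top homogeneous parts of these maps, taken modulo $V$, have nonzero values $v_\omega$.

Restrict $s$ to a short segment $s_0+\tau s_1$, and fix the $V$-component of $X$. The cutoffs are then nearly independent of $\tau$, and they can be absorbed into the factors with $\omega\ne0$. We obtain a polynomial pattern on $\R^{2d}/V$ whose leading coefficients are substantial multiples of the $v_\omega$.

The quoted theorem shows that $\int\cD_V(X+\sum h_i)\prod b_i$ is substantial, where the $h_i$ range over multiples of the $v_\omega$. The restriction of one $h_i$ to a short segment is absorbed into $b_j$ for some $j\ne i$. Expand $\cD_V$, add to each $h_i$ a bounded element of $V$, and apply (i) with the subspaces $V+\R v_\omega$.
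\end{proof}

\subsection{Proof of Lemma \ref{leminv}}
We first prove $\mathrm A(V)$ by downward induction on $\dim V$, with constants depending on $V$. If $V$ contains $V_x$ or $V_y$, then $\phi$ is a function of one variable, and a cutoff of $\phi$ is itself an atom.

Otherwise, apply Lemma \ref{lempet}. Remove the subspaces $V_i$ one at a time by Lemma \ref{lemrem} and (ii). This leaves only copies of $V_x$ and $V_y$, which Lemma \ref{lemlow} removes. So $\cD$ correlates with a member of $\cS$. By Lemma \ref{lematom}(b), $\La_0(\chi,G,H)$ is substantial for some atom $\chi$. By Lemma \ref{lematom}(a), $G$ correlates with an atom.

This holds for every $G$ for which $\La_0(\phi,G,H)$ is substantial. Take $G$ to be a cutoff of the conjugate of $\int H\phi\,dt$. Then $\La_0(\phi,\chi',H)$ is substantial for some atom $\chi'$. A second use of Lemma \ref{lematom}(a) proves $\mathrm A(V)$.

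The assertion $\mathrm A(0)$ involves only finitely many subspaces, so its constants and degrees depend only on $d$. We now extend it to $F$ of bounded support with $\|F\|_2\le1$. Let $|\La_0(F,G,H)|\ge\eta$. Let $T$ be the operator with kernel $H$ that maps functions of $(x,y)$ to functions of $(y,z)$, acting for each fixed $y$. Let $Y$ be the set where $\|F(\cdot,y)\|_2\le C/\eta$. Then $\|T(F\Id_Y)\|_2\gtrsim\eta$.

By (S), for a fixed large $k$, the function $F_1=(T^*T)^k(F\Id_Y)$ is $O(1/\eta)$ pointwise. Also $\|TF_1\|_2\gtrsim\eta^C$, by the spectral theorem. So $\mathrm A(0)$ shows that $F_1$ correlates with an atom. By Lemma \ref{lematom}(a), if $T\Phi$ or $T^*\Phi$ correlates with an atom and $\|\Phi\|_2\lesssim1$, then $\Phi$ does too. After $2k$ such steps, $F\Id_Y$ correlates with an atom. Hence so does $F$.

Finally, $\kappa$ is an absolutely convergent integral of characters of $(x,y,z)$, and these preserve the class of atoms. Lemma \ref{leminv} follows by contraposition. \qed

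\section{The Linear Oscillatory Integral}\label{secOsc}

In this section we prove Lemma \ref{lemosc}, and $y$ stands for $x-\gamma(t)$. For a vector field $\xi$ put $\xi_x(t)=\xi(y)\cdot\gamma'(t)$. Let $\cK$ be the space of polynomial vector fields such that $\xi_x$ has degree less than $D$ for every $x$. The symbol $|\cdot|$, applied to a polynomial, denotes the size of all its coefficients.

\subsection{Stability of the stationary points}

\begin{lemma}\label{lemrig}
The space $\cK$ is finite-dimensional. Moreover, let $a_x$ and $b_y$ be measurable families of polynomials of degrees less than $D$ and less than $d$. If $a_x(t)=b_y(t)$ almost everywhere on $B_0=[-1,1]^{d+1}$, then both sides equal $\xi_x(t)$ there for some $\xi\in\cK$.
\end{lemma}

\begin{proof}
Work near an interior point of $B_0$, and let $\nu$ be a smooth probability measure on a short arc of $\gamma$. If $|a_x|>C_1R$, then $|b_y|>R$ for half of the $t$ in the arc. Thus $\Id_{\{|a|>C_1R\}}\le2\nu*\Id_{\{|b|>R\}}$, and the symmetric inequality holds as well. Iterate until the convolution power is bounded, as in (S), and then take $R$ large. It follows that $a$ and $b$ are locally bounded.

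Write $b_y(t)=\xi(y)\cdot\gamma'(t)$. At a fixed $t$, the equations $\partial_t^k\xi_x(t)=0$, $k\ge D$, form a system with constant coefficients for $\xi$; we may mollify $\xi$ first. The symbol of this system has a kernel vector $v\ne0$ at $\zeta\in\mathbb C^d$ only if $(v\cdot\gamma'(t))e^{-\zeta\cdot\gamma(t)}$ is a polynomial. This forces $\zeta=0$. By the Nullstellensatz, the maximal minors of the symbol generate all monomials of some degree $m$. By Cramer's rule, all derivatives of $\xi$ of order $m$ vanish. Both assertions follow.
\end{proof}

\begin{lemma}\label{lemstab}
Let $a_x,b_y$ be families as in Lemma \ref{lemrig}, and let $E_0$ be bounded. Suppose $|a_x(t)-b_y(t)|\le1$ on a set $\Sigma\subset E_0\times[-C,C]$ of measure $\delta<1/2$. Put $R=\exp(C\log^2(1/\delta))$. Then for some $\xi\in\cK$ we have $|a_x-\xi_x|\le R$ on a subset of $E_0$ of measure at least $1/R$.
\end{lemma}

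\begin{proof}
Write $\gamma(t_0+t)=\gamma(t_0)+A_{t_0}\gamma(t)$, and let $D_r$ be the dilation $x_i\mapsto r^ix_i$. The maps
$$(x,t)\mapsto(x_0+A_{t_0}D_rx,\,t_0+rt)$$
form a group. It acts affinely on $y$ and preserves the problem. A {\it block} $B$ of radius $r_B=r\le1$ and centre $(x_0,t_0)$ is the image of $B_0$ under such a map. Let $m_B$ be its normalized measure, and write $[E,F]=\{(x,t):x\in E,\ y\in F\}$.

Let $\e$ be a small constant. Put $\rho=(\e\delta)^{C/\e}$ and $\beta=\e^3/\log(1/\rho)$. Choose $B$, $E\subset E_0$ and $F$ so as to maximize
$$r_B^\beta\,\frac{m_B(\Sigma\cap[E,F])}{m_B([E,F])^{1-\e}}$$
up to a factor $1+\e^3$. This quantity is then $\gtrsim\delta$. So $Z=m_B([E,F])\ge(c\delta)^{1/\e}$ and $\log(1/r_B)\lesssim_\e\log^2(1/\delta)$.

Rescale so that $B=B_0$, and put $m=m_B$. Let $\mu$ and $\nu$ be the normalized restrictions of $m$ to $\Sigma\cap[E,F]$ and to $[E,F]$. Let $A$ be the infimum of the numbers $A'$ such that, for some $\xi\in\cK$,
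$$\nu\big\{|a_x-\xi_x|+|b_y-\xi(y)\cdot\gamma'|\le A'\big\}\ge1/2 .$$
It suffices to show that $A\le1/\e$ when $\e$ is small enough, for the lemma then follows by undoing the scaling.

Suppose this fails along a sequence $\e\to0$. Subtract a solution $\xi$ that works for $A'=2A$, and divide by $A$. Now $|a_x(t)-b_y(t)|\le\e$ on $\Sigma$. At least half of $\nu$ has $|a_x|+|b_y|\le2$, while no $\xi\in\cK$ works for $A'=1/2$. Compactify the two spaces of polynomials by spheres at infinity. Along a subsequence, the laws of $(x,t,a_x,b_y)$ under $\mu$ and $\nu$ converge to probability measures $\mu_\infty$ and $\nu_\infty$.

Let $B'$ be a block of radius $\rho$ with centre uniformly distributed in $B_0$. The average of $m_{B'}$ differs from $m$ by $O(\rho)$ in total variation. Apply maximality to $B'$ and to subsets $E'\subset E$, $F'\subset F$. Then average over the centres in a rectangular box $U$, using Jensen's inequality. We get
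$$\mu(U\cap[E',F'])\le(1+O(\e^3))\,\nu(U\cap[E',F'])^{1-\e}+o(1).$$
Hence $\mu_\infty\le\nu_\infty$, and so $\mu_\infty=\nu_\infty$.

Taking $E'=E$ and $F'=F$, we also see that $Y=m_{B'}([E,F])/Z$ satisfies $\E Y=1+O(\e^3)$ and $\E Y^{1-\e}\ge1-O(\e^3)$. Since $(1-\e)Y+\e-Y^{1-\e}\ge\e(\sqrt Y-1)^2$, this gives
\begin{equation}\label{equi}
\E|Y-1|=O(\e).
\end{equation}

Take a grid of mesh $\rho^{1/2}$. Let $\sigma_x$ be the distribution of $a$ on the part of $E$ lying in the cube of $x$. Define $\tau_y$ in the same way from $b$ and $F$. Let $\Phi,\Psi$ be continuous, and let $\chi$ be smooth and supported in the interior of $B_0$. By (S),
$$\int\chi\,\Phi(a_x)\Psi(b_y)\,d\nu=\int\chi\,\sigma_x(\Phi)\tau_y(\Psi)\,d\nu+O(\rho^c/Z),$$
and the error tends to zero. The function $\sigma_x(\Phi)\tau_y(\Psi)$ is constant on all but a proportion $O(\rho^{1/2})$ of the blocks $B'$. So by (\ref{equi}) we may replace $\nu$ by $m$ on the right.

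Pass to weak limits of $\sigma_x$ and $\tau_y$, and use the compactness in (S). This shows that, under $\nu_\infty$, the point $(x,t)$ is uniformly distributed in $B_0$. Given $(x,t)$, the labels $a$ and $b$ are independent, with laws $\sigma_x$ and $\tau_y$.

Under $\mu_\infty$ we have $a(t)=b(t)$ when both labels are finite. If exactly one label is infinite, then the polynomial giving its direction vanishes at $t$. By the description of $\nu_\infty$, this event has probability zero. Hence $\sigma_x(\text{finite})=\tau_y(\text{finite})\in\{0,1\}$ almost everywhere. This function is annihilated by $\partial_t$ and by $\partial_t+\gamma'(t)\cdot\nabla_x$, whose brackets span. It is therefore constant, and it equals $1$ because half of the mass is finite.

Independent variables that agree almost surely are constant. So $\sigma_x$ and $\tau_y$ are point masses, and by Lemma \ref{lemrig} they are given by some $\xi\in\cK$. This $\xi$ works for $A'=1/2$ when $\e$ is small, which is a contradiction.
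\end{proof}

\subsection{The Stationary Phase}
Fix a smooth cutoff $\chi(t)$, and for bounded $E$ put
$$T_Ef(x)=\Id_E(x)\int f(x-\gamma(t))e^{iP_x(t)}\chi(t)\,dt .$$
By (S), its $L^2$ norm satisfies $\|T_E\|\lesssim|E|^c$. If $\nabla\varphi\in\cK$, we may add $\varphi(y)$ to the phase without changing this norm. This subtracts $(\nabla\varphi)_x$ from $P_x'$, and we call it a change of gauge.

We say that $E$ has {\it width} $\lambda$ if some $\xi\in\cK$ satisfies $|P_x'-\xi_x|\le\lambda$ on $E$ and $|d\xi|\le\lambda^2$. Here $d\xi$ is the curl. After a change of gauge we may assume $|\xi|\lesssim|d\xi|$.

\begin{lemma}\label{lemstep}
There is $c_1>0$ with the following property. Let $E$ have width $\lambda$, let $\|T_E\|\ge\delta$, and suppose $R=\exp(C\log^2(2/\delta))\le\lambda^{c_1}$. Then $E$ has a subset of width $\lambda^{1-c_1}$ and measure at least $1/R$.
\end{lemma}

\begin{proof}
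By (S) and truncation, $\|T_Ef\|_2\gtrsim\delta^C$ for some $|f|\le1$. Let $\theta=\lambda^{-c_0}$, where $c_1\ll c_0\ll1$, and put $w=\theta\lambda$. Let $\phi$ be a bump function with integral $1$, and put $\nu=(P_x'-\xi_x)(t)$. Averaging $t$ over short intervals gives
\begin{equation}\label{vdc}
\iint\Id_E(x)\Big|\int\phi(s)f\big(x-\gamma(t+\tfrac sw)\big)\exp i\Big(\frac{\nu s}w+\int_t^{t+s/w}\xi_x\Big)ds\Big|^2dx\,dt\gtrsim\delta^C .
\end{equation}
The phase error made here is $O(\lambda/w^2)$.

Partition the space of $y$ into cubes $J$ of side $1/(\theta w)$ with centres $y_J$. For $y\in J$ we replace $f$ by $f\Id_J$, which affects only a proportion $O(\theta)$ of the $y$. Put $f_J=e^{-i\xi(y_J)\cdot y}f\Id_J$. In terms of $f_J$, the constant part of $\xi$ disappears. The rest of $\xi$ may be replaced by its linear part $\xi_J$ at $y_J$, with a phase error $O(\theta^{-C}/\lambda)$. The remaining phase has derivatives $O(\theta^{-3})$ in $s$.

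Expand the exponential of this phase in a Fourier series in $s$. For frequencies $\zeta$ of $f_J$ with $|\zeta|\ge w\theta^{-C_1}$, the multiplier in $s$ has linear coefficient close to $\zeta\cdot\gamma'(t)/w$. By (P) and Plancherel's theorem, these frequencies contribute $O(\theta^{cC_1-C})$ after integration in $t$. So, for a large constant $C_1$, we may mollify $f_J$ at scale $\theta^{C_1}/w$. We may then replace the arc by its tangent line, with an error $O(\theta^{-C}/\lambda)$. The inner integral in (\ref{vdc}) becomes, in absolute value,
$$\big|\hat\phi\big((\mathsf D_t-\nu)/w\big)f_J(y)\big|,\qquad\mathsf D_t=\gamma'(t)\cdot(-i\nabla-\xi_J).$$

This function is bounded, and it is Lipschitz in $(t,\nu/\lambda)$ with constant $\theta^{-C}$. Partition $E$ into $\theta^{-C}$ sets on which $(P_x'-\xi_x)/\lambda$ is nearly constant, and localize $t$ in the same way. By (S), we may then replace the square of this function by its averages over the cubes $J$. The cost is $\theta^{-C}(\theta w)^{-c}$, which is acceptable if $c_0$ is small.

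Put $\Pi_t=|\hat\phi|^2((\mathsf D_t-\nu)/w)$, where $\nu$ is evaluated at $x=y+\gamma(t)$. We conclude that
\begin{equation}\label{proj}
y+\gamma(t)\in E,\qquad\langle\Pi_tf_J,f_J\rangle\gtrsim\delta^C\|f_J\|_2^2>0
\end{equation}
on a set of $(y,t)$ of measure $\gtrsim\delta^C$.

For fixed $y$, integrate (\ref{proj}) in $t$ and square. This gives $\|\Pi_t\Pi_{t'}\|\gtrsim\delta^C$ on a set of $(y,t,t')$ of measure $\gtrsim\delta^C$. The commutator of $\mathsf D_t$ and $\mathsf D_{t'}$ is a scalar of modulus $\omega=|d\xi(y_J)(\gamma'(t),\gamma'(t'))|$. In the Schr\"odinger representation, a Hilbert--Schmidt estimate gives $\|\Pi_t\Pi_{t'}\|\lesssim w\omega^{-1/2}$. Since the vectors $\gamma'(t)$ span $\R^d$, (P) yields
$$|d\xi|\lesssim w^2\delta^{-C}=\theta^2\lambda^2\delta^{-C}.$$

Change the gauge so that $|\xi|$ obeys the same bound, and repeat the argument with $\theta^{1/2}$ in place of $\theta$. The phase coming from $\xi_J$ is now $O(\theta^{1/2}\delta^{-C})$, so we may take $\xi_J=0$. Then the $\Pi_t$ are Fourier multipliers. By (\ref{proj}) and Plancherel's theorem, there is $\zeta(y)$ such that
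$$|(P_x'-\xi_x)(t)-\zeta(y)\cdot\gamma'(t)|\lesssim\theta^{1/2}\lambda\delta^{-C}$$
on a set of measure $\gtrsim\delta^C$ on which $x\in E$.

Lemma \ref{lemstab} gives $\xi'\in\cK$ with $|P_x'-\xi_x-\xi'_x|\le\theta^{1/2}\lambda R$ on a subset of $E$ of measure $1/R$. By (P), $|\xi'|\le\lambda R^C$. Hence $|d(\xi+\xi')|\le\lambda^{2-2c_1}$, and this subset has width $\lambda^{1-c_1}$.
\end{proof}

\subsection{Proof of Lemma \ref{lemosc}}
Let $E=\{g\ne0\}$, so that $\|T_E\|$ is substantial. For $\nabla\varphi\in\cK$ put
$$E(\varphi,\lambda)=\{x\in E:\|P_x+\varphi(x-\gamma(\cdot))\|\le\lambda\},\qquad M(\lambda)=\sup_\varphi\|T_{E(\varphi,\lambda)}\| .$$
Then $M(\lambda)\to\|T_E\|$ as $\lambda\to\infty$. We claim that there is $\e>0$ such that, for large $\lambda$,
\begin{equation}\label{desc}
M(\lambda)\le M(\lambda^{1/2})+2\delta,\qquad\delta=\exp(-\log^\e\lambda).
\end{equation}
Summing (\ref{desc}) along $\lambda^{2^k}$ shows that $M(\lambda)$ is substantial for a moderate $\lambda$. Since $\|T_{E'}\|\lesssim|E'|^c$, the lemma follows.

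To prove (\ref{desc}), change the gauge so that $\varphi=0$. Let $E'\subset E(0,\lambda)$ satisfy $\|T_{E'}\|\ge\delta$. It has width $O(\lambda)$. Remove subsets given by Lemma \ref{lemstep} until the norm of the remainder is less than $\delta/2$. Only $O(R)$ subsets are removed, so one of them has norm $\gtrsim\delta/R$.

Fix a small $\beta>0$, and repeat this step a bounded number of times, until the width is below $\lambda^{\beta/3}$. If $\e$ is small, all the losses are $\lambda^{o(1)}$. Since $|\xi|\lesssim|d\xi|$ in a suitable gauge, we obtain a subset of $E'$ of measure $\lambda^{-o(1)}$ that lies in some $E(\varphi,\lambda^\beta)$.

By exhaustion, $E(0,\lambda)$ is therefore a disjoint union of a set of norm at most $\delta$ and of $n=\lambda^{o(1)}$ sets $E_i\subset E(\varphi_i,\lambda^\beta)$. Join $i$ to $j$ when $|\nabla\varphi_i-\nabla\varphi_j|\le\lambda^{1/4}$. The union of the $E_i$ in one connected component lies in some $E(\varphi,\lambda^{1/2})$.

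Let $\E_\rho$ denote averaging over a grid of mesh $\rho=\lambda^{-c_2}$, with $c_2$ small. By Fourier expansion in $t$ and (S),
$$\|T_{E_i}-T_{E_i}e^{i\varphi_i}\E_\rho e^{-i\varphi_i}\|\lesssim\lambda^{C\beta}\rho^c .$$
If $i$ and $j$ are in different components, then (P) gives $\|\E_\rho e^{i(\varphi_j-\varphi_i)}\E_\rho\|\lesssim\lambda^{-c}$ on bounded sets. So, for small $\beta$, we have $\|T_{E_i}T_{E_j}^*\|\lesssim\lambda^{-c}$. The sets $E_i$ are disjoint, and hence
$$\|T_{\bigcup E_i}\|^2\le M(\lambda^{1/2})^2+O(n^2\lambda^{-c}).$$
This proves (\ref{desc}), and with it Lemma \ref{lemosc} and Theorem \ref{thm1}. \qed

\end{document}
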